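\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\E{\mathcal{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title[The Tits alternative for connected groups]{The Tits alternative for connected groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

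\begin{document}
\subjclass[2020]{14E07, 14R20, (20E05, 17B66)}

\begin{abstract}
We prove that a connected group of birational transformations of an $n$-dimensional variety in characteristic zero either contains a nonabelian free group or is solvable of derived length at most $2n$. In particular, the flows of finitely many locally nilpotent derivations on an affine variety generate either a unipotent algebraic group or a group with a nonabelian free subgroup. This answers a question of \textsc{Arzhantsev} and \textsc{Zaidenberg}. We also show that a finitely generated group of automorphisms of a variety which satisfies a law is virtually solvable.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the existence of free subgroups in the groups $\Aut(X)\subset\Bir(X)$ of automorphisms and of birational transformations of an algebraic variety $X$. The ground field $k$ is algebraically closed of characteristic zero, and all varieties are irreducible.

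By a theorem of \textsc{Tits} \cite{Ti}, a subgroup of $\GL_m(k)$ is virtually solvable or contains a nonabelian free group. The same alternative was proved by \textsc{Lamy} \cite{La} for $\Aut(\C^2)$, and by \textsc{Cantat} \cite{Ca} and \textsc{Urech} \cite{Ur} for birational transformations of complex surfaces. In dimension three it is known for certain groups of tame automorphisms \cite{BFL}, \cite{LP}. These proofs use actions on spaces of nonpositive curvature. For $\Aut(\C^3)$ and for the higher Cremona groups the alternative is an open problem.

Many of the groups met in affine geometry are generated by flows of locally nilpotent derivations (LNDs). For such groups the following question comes from the work of \textsc{Arzhantsev} and \textsc{Zaidenberg} \cite{AZ1}, \cite{AZ2}.

\smallskip
\textit{Let $X$ be an affine variety and let $G\subset\Aut(X)$ be generated by finitely many unipotent algebraic subgroups. Is $G$ either a unipotent algebraic group or a group containing a nonabelian free subgroup?}

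\smallskip\noindent
They gave a positive answer for root subgroups on toric varieties \cite{AZ1} and for complex surfaces \cite{AZ2}. In all dimensions \textsc{Kraft} and \textsc{Zaidenberg} \cite{KZ} showed that $G$ is algebraic if it is solvable. The structure of connected solvable groups of automorphisms has since been studied by \textsc{Cantat}, \textsc{Kraft}, \textsc{Regeta} and \textsc{van Santen} \cite{CKRS}. What was missing is a way to find free subgroups when the group is not solvable.

We do this for all connected groups of birational maps. The following notions go back to \textsc{Demazure} \cite{De} and \textsc{Ramanujam} \cite{Ra}.

\begin{definition}\label{deffam}
A \textit{family} $g$ over a variety $S$ is a birational map $(s,x)\mapsto(s,g_s(x))$ of $S\times X$ which induces an isomorphism $U_g\to U_g'$ between two open subsets meeting every fibre $\{s\}\times X$. The maps $g_s\in\Bir(X)$ are its \textit{members}. It is a family \textit{in} a subgroup $G\subset \Bir(X)$ if all its members belong to $G$. The group $G$ is \textit{connected} if each of its elements is a member of a family in $G$ which also has the identity as a member.
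\end{definition}

Examples are the groups generated by any collection of connected algebraic subgroups and, for affine $X$, the connected closed subgroups of the ind-group $\Aut(X)$. We prove:

\begin{theorem*}[see Theorem \ref{main}]
Let $X$ be a variety of dimension $n$. A connected subgroup of $\Bir(X)$ either contains a nonabelian free group or is solvable of derived length at most $2n$.
\end{theorem*}

\begin{corollary*}[see Corollary \ref{AZ}]
The question above has a positive answer for every affine variety.
\end{corollary*}

For groups which are not connected we obtain a weaker alternative. Recall that a \textit{law} of a group is a nontrivial element of a free group which vanishes under every substitution of elements of the group.

\begin{theorem*}[see Theorem \ref{laws}]
Let $X$ be a variety and $\Gamma\subset\Aut(X)$ a finitely generated subgroup. Either $\Gamma$ is virtually solvable, or its profinite completion contains a nonabelian free group. In the second case $\Gamma$ satisfies no law.
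\end{theorem*}

For linear groups the statement about laws is a theorem of \textsc{Platonov} \cite{Pl}, and profinite versions were given by \textsc{Larsen} and \textsc{Shalev} \cite{LS}. We do not prove that $\Gamma$ itself contains a nonabelian free group. Thus the Tits alternative for arbitrary subgroups of $\Aut(X)$ remains open.

One step of our method resembles the work of \textsc{Kutzschebauch} and \textsc{Leuenberger} \cite{KL} on Danielewski surfaces. They contract the vector fields belonging to a group of automorphisms with an invariant volume form. Each field is thereby replaced by a function, and a Lie bracket becomes a derivative of that function. A general group has no invariant volume form. However, a connected group without free subgroups preserves a fibration or, on a generically finite cover, a line field. We contract its vector fields with forms transverse to this line field. The bracket relation then says that the resulting functions are first integrals, as in the classical theory of infinitesimal symmetries. If one of them is not constant, we obtain an invariant fibration and use induction. If all are constant, we obtain a linear representation.

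The second theorem uses an observation of \cite{KL}: a bracket is a limit of differences of conjugates, so the conjugates of the given vector fields already span their Lie algebra. We apply it in the $p$-adic setting of \textsc{Bass} and \textsc{Lubotzky} \cite{BL} and of \textsc{Cantat} and \textsc{Xie} \cite{CX}.

Section 2 collects, with proofs, the facts about families that we need. In Section 3 we prove the alternative for connected groups. Section 4 treats finitely generated groups and is independent of the two sections before it.

\section{Families of Birational Maps}

Let $X$ be a variety of dimension $n\geq1$ and put $K=k(X)$. In this section and the next only the birational type of $X$ matters, so we may take $X$ smooth and affine. Rational vector fields are identified with elements of $\Der_k(K)$, and $G^{(j)}$ denotes the $j$-th derived subgroup of $G$.

We call a group \textit{small} if it has no nonabelian free subgroup. A free subgroup of a quotient can be lifted, so subgroups and quotients of small groups are small. We use the theorem of \textsc{Tits} together with the Lie--Kolchin theorem in the following form.

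\begin{theorem}[\cite{Ti}]\label{tits}
A small subgroup of $\GL_m(k)$ is virtually solvable. Hence the identity component of its Zariski closure is conjugate to a group of upper triangular matrices.
\end{theorem}

\subsection{Connected groups}
If $g$ and $h$ are families, then so are the inverse $s\mapsto g_s^{-1}$, the product $(s,t)\mapsto g_sh_t$, and the pull-back of $g$ under a morphism of parameter varieties. Pulling back to a resolution of singularities does not change the set of members. We therefore assume that all parameter varieties are smooth.

\begin{lemma}\label{basic}
\begin{enumerate}
\item Let $g$ be a family over $S$ and $f\in K$. If $f\circ g_s=f$ for all $s$ in a dense subset of $S$, then this holds for all $s\in S$.
\item A finite connected group is trivial.
\item If $G$ is connected, then every finite subset of $G$ is contained, together with the identity, in one family in $G$. All derived subgroups of $G$ are connected.
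\item For any subgroup $G\subset \Bir(X)$ let $G^\circ$ be the set of members of those families in $G$ which contain the identity. Then $G^\circ$ is a connected subgroup, and $g_s^{-1}g_t\in G^\circ$ for every family $g$ in $G$ and all $s,t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $f(g_s(x))-f(x)$ is regular on an open subset of $S\times X$ which meets every fibre, and it vanishes on a dense subset.

(2) A family $g$ in a finite group takes some value $a$ on a dense set of parameters. By (1), applied to $a^{-1}g$, it is constant.

For (3) and (4) take products and inverses of families, and the commutator families $(s,t)\mapsto g_s^{-1}h_t^{-1}g_sh_t$.
\end{proof}

\subsection{Vector fields of a family}

\begin{definition}
Let $g$ be a family over $S$ and $v$ a tangent vector of $S$ at $s$. The \textit{velocity field} $\xi_g(v)\in\Der_k(K)$ is the rational vector field whose value at a general point $x$ is the derivative of $s'\mapsto g_s^{-1}g_{s'}(x)$ at $s'=s$ in the direction $v$. For $G\subset\Bir(X)$ we let $L(G)$ be the $k$-linear span of the velocity fields of all families in $G$.
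\end{definition}

For the flow of an LND the velocity fields are the constant multiples of that LND.

\begin{lemma}\label{velocity}
\begin{enumerate}
\item For tangent vectors $v$ at $s$ and $w$ at $t$ we have
\[
\xi_{gh}(v,w)=h_t^*\,\xi_g(v)+\xi_h(w),\qquad \xi_{g^{-1}}(v)=-(g_s^{-1})^*\xi_g(v).
\]
\item The space $L(G)$ is invariant under $G$.
\item If $0\neq\Theta\in\Der_k(K)$ and $G$ preserves the line $K\Theta$, then $[V,\Theta]\in K\Theta$ for all $V\in L(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formulas in (1) follow by differentiating the identities
\[
(g_sh_t)^{-1}g_{s'}h_{t'}=h_t^{-1}(g_s^{-1}g_{s'})h_t\cdot h_t^{-1}h_{t'},\qquad
g_sg_{s'}^{-1}=g_s(g_s^{-1}g_{s'})^{-1}g_s^{-1}.
\]
For $a\in G$ the family $a^{-1}ga$ has the velocity fields $a^*\xi_g(v)$, which gives (2). In (3) we have $(g_s^{-1}g_{s'})^*\Theta\wedge\Theta=0$ for all $s'$. The derivative of this equation at $s'=s$ in the direction $v$ is $[\xi_g(v),\Theta]\wedge\Theta=0$.
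\end{proof}

\subsection{Invariant functions}
The next lemma is a form of Rosenlicht's theorem. For groups of automorphisms see \textsc{Popov} \cite{Po}.

\begin{lemma}\label{orbit}
Let $H\subset\Bir(X)$ be a subgroup with $K^H=k$. Let $\mathcal S$ be a collection of families in $H$, each containing the identity. Assume that $\mathcal S$ is closed under products and that every element of $H$ is a member of some family in $\mathcal S$. Then there is a $g\in\mathcal S$ for which $(s,x)\mapsto(x,g_s(x))$ is dominant. The velocity fields of this family span $\Der_k(K)$ over $K$.
\end{lemma}

\begin{proof}
For $g\in\mathcal S$ let $R_g\subset X\times X$ be the closure of the image of the map in the statement. It is irreducible, and it is the closure of the union of the graphs of the $g_s$. Hence $R_g\cup R_h\subset R_{gh}$. If $R=R_g$ has maximal dimension, it therefore contains the graph of every element of $H$.

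Suppose $R\neq X\times X$. A nonzero regular function vanishing on $R$ gives a relation
\[
\sum_{i=1}^r c_i\cdot(u_i\circ b)=0\quad\text{for all } b\in H,
\]
with nonzero $c_i\in K$ and with $u_i\in k[X]$ linearly independent over $k$. Choose such a relation with $r\geq 1$ minimal and $c_1=1$. Composing with $a\in H$ gives the same relation with coefficients $c_i\circ a$. The difference of the two relations is shorter, so $c_i\circ a=c_i$ for all $i$ and $a$. Thus $c_i\in k$, and the case $b=\id$ contradicts the independence of the $u_i$.

So the map is dominant. By generic smoothness, for general $(s,x)$ the map $v\mapsto dg_s(\xi_g(v)(x))$ is onto the tangent space at $g_s(x)$. This proves the last claim.
\end{proof}

\section{Connected Groups without Free Subgroups}

We will show by induction on $n$ that a small connected group has derived length at most $2n$.

\subsection{Invariant fibrations}

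\begin{definition}
A subgroup $G\subset\Bir(X)$ is \textit{primitive} if it preserves no subfield $k\subset K_1\subset K$ whose transcendence degree lies strictly between $0$ and $n$.
\end{definition}

\begin{proposition}\label{imprim}
Assume that for all $0<m<n$, small connected groups of birational maps of $m$-dimensional varieties have derived length at most $2m$. Let $G\subset\Bir(X)$ be small, connected and not primitive. Then $G^{(2n)}=1$.
\end{proposition}

\begin{proof}
Let $K_1$ be an invariant subfield of transcendence degree $m$, where $0<m<n$. We replace it by its algebraic closure in $K$, which is also invariant, and write $K_1=k(Y)$. After shrinking $X$ and $Y$, the inclusion $K_1\subset K$ comes from a smooth surjective morphism $\pi\colon X\to Y$ with irreducible fibres $X_y$. Let $w_d$ be the iterated commutator word in $2^d$ letters whose values generate the $d$-th derived subgroup.

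\smallskip
\textit{The action on the base.} The image $\bar G$ of $G$ in $\Bir(Y)$ is small. Let $g$ be a family in $G$ over $S$ and let $f\in K_1$. The rational function $f(g_s(x))$ on $S\times X$ lies in $K_1$ for each fixed $s$, so it is killed by all $K_1$-derivations of $K$. It is therefore algebraic over $k(S\times Y)$. Since the fibres of $\pi$ are irreducible, it belongs to $k(S\times Y)$. The same holds for $g^{-1}$. Thus $g$ induces a birational map of $S\times Y$ over $S$, and over a dense open subset $S_0\subset S$ this is a family in $\bar G$.

By Lemma \ref{basic}(4) and the assumption, applied to $\bar G^\circ$, the maps
\[
w_{2m}\bigl(g_{s_1}^{-1}g_{t_1},\,g_{s_2}^{-1}g_{t_2},\ldots\bigr)
\]
fix $K_1$ pointwise whenever all $s_i,t_i$ lie in $S_0$. They are members of one family over a power of $S$. By Lemma \ref{basic}(1) they fix $K_1$ pointwise for all $s_i,t_i\in S$. Now Lemma \ref{basic}(3) shows that the connected group $H=G^{(2m)}$ fixes $K_1$ pointwise.

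\smallskip
\textit{The action on the fibres.} For $y\in Y$ let $H_y$ consist of the elements of $H$ which are local isomorphisms at the generic point of $X_y$. They commute with $\pi$ and thus induce birational maps of $X_y$. So $H_y$ is a subgroup, and its image $\bar H_y\subset\Bir(X_y)$ is small.

Put $d=2(n-m)$ and suppose that $a=w_d(a_1,a_2,\ldots)\neq\id$ for some $a_i\in H$. Choose a family $g$ in $H$ with $g_{s_0}=\id$ and $g_{s_i}=a_i$. Take a point $x$ at which $a$ is defined, with $a(x)\neq x$ and $(s_i,x)\in U_g$ for all $i\geq0$. Let $y=\pi(x)$. The parameters $s$ for which $U_g$ meets $\{s\}\times X_y$ form an open set containing all $s_i$. Over this set $g$ restricts to a family in $\bar H_y$. Hence the restrictions of the $a_i$ lie in $\bar H_y^\circ$, and this group has derived length at most $d$ by the assumption. So $a$ is the identity on $X_y$, which contradicts $a(x)\neq x$.

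It follows that $G^{(2n)}=H^{(d)}=1$.
\end{proof}

\begin{lemma}\label{normal}
If $G$ is primitive and $H\neq1$ is a connected normal subgroup of $G$, then $K^H=k$.
\end{lemma}

\begin{proof}
The field $K^H$ is invariant under $G$, so its transcendence degree is $0$ or $n$. In the second case $K$ is finite over $K^H$. Then $H$ is finite, and hence trivial by Lemma \ref{basic}(2).
\end{proof}

\subsection{An invariant line field}

\begin{lemma}\label{line}
Let $G\subset\Bir(X)$ be small and connected with $K^G=k$. Then there is a variety $\tilde X$ of dimension $n$ and an injective homomorphism $G\to\Bir(\tilde X)$ whose image is connected and preserves the line spanned over $k(\tilde X)$ by a nonzero rational vector field.
\end{lemma}

\begin{proof}
By Lemma \ref{orbit} there are a family $g$ in $G$, over $S$ say, and a point $x\in X$ such that $S_x=\{s:(s,x)\in U_g\}$ is not empty and the map $S_x\to X$, $s\mapsto g_s(x)$, is dominant.

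Let $G_x$ be the group of elements of $G$ which are local isomorphisms at $x$ and fix $x$. Its image in $\GL(T_xX)$ is small. By Theorem \ref{tits} some line $\ell\subset T_xX$ has a finite orbit under $G_x$. Inside the bundle $\mathbb P(TX)$ of tangent lines consider the set
\[
Q=\{\,da(\ell): a\in G \text{ is a local isomorphism at } x\,\}.
\]
If $a(x)=b(x)$ for two such elements, then $a^{-1}b\in G_x$. Hence $Q\to X$ has finite fibres, and every constructible subset of $Q$ has dimension at most $n$. Let $\tilde X$ be the closure of $\{dg_s(\ell):s\in S_x\}$. It is irreducible, has dimension $n$ and dominates $X$.

Let $h$ be a family in $G$ over $T$ which contains the identity. The open set
\[
W=\{(t,s)\in T\times S_x:(t,g_s(x))\in U_h\}
\]
meets $\{t\}\times S_x$ for every $t$, because $s\mapsto g_s(x)$ is dominant. The morphism $W\to\mathbb P(TX)$ given by $(t,s)\mapsto dh_t\,dg_s(\ell)$ takes values in $Q$. The closure of its image is thus irreducible of dimension at most $n$. It contains $\tilde X$, since $h_t=\id$ for some $t$, and so it equals $\tilde X$. Consequently the differential of each $h_t$ maps $\tilde X$ to itself where it is defined.

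As $G$ is connected, we obtain a birational action of $G$ on $\tilde X$. The action is faithful because it covers the action on $X$. Every family $h$ in $G$ lifts to a family on $\tilde X$, defined on the preimage of $U_h$, so the image is connected.

Finally, $\tilde X\to X$ is \'etale at a general point $q$. The point $q$ is itself a tangent line of $X$, and it lifts to a line in $T_q\tilde X$. These lines form a rational line field on $\tilde X$, which is invariant by construction.
\end{proof}

\subsection{From vector fields to functions}
In Lemma \ref{functions} and Proposition \ref{prim} we assume that $n\geq2$, that $G\neq1$ is connected and primitive, and that $G$ preserves a line $K\Theta\subset\Der_k(K)$. We write $L=L(G)$.

By Lemmas \ref{normal} and \ref{orbit} there are $V_1,\ldots,V_{n-1}\in L$ which together with $\Theta$ form a $K$-basis of $\Der_k(K)$. Let $\alpha_1,\ldots,\alpha_{n-1}$ be the rational 1-forms with $\alpha_i(\Theta)=0$ and $\alpha_i(V_j)=\delta_{ij}$. To a vector field $V$ we attach the functions $i_V\alpha_1,\ldots,i_V\alpha_{n-1}$. They determine $V$ modulo $K\Theta$.

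\begin{remark}
For any rational volume form $\omega$, Cramer's rule gives
\[
i_V\alpha_i=\frac{\omega(\Theta,V_1,\ldots,V_{i-1},V,V_{i+1},\ldots,V_{n-1})}{\omega(\Theta,V_1,\ldots,V_{n-1})}.
\]
On a surface, if $i_V\omega=dF$ and $i_{V_1}\omega=dF_1$ as in \cite{KL}, this is $\Theta(F)/\Theta(F_1)$.
\end{remark}

\begin{lemma}\label{functions}
For every $V\in L$ the functions $i_V\alpha_i$ are constant. Hence $E=L/(L\cap K\Theta)$ has dimension $n-1$ over $k$.
\end{lemma}

\begin{proof}
Write $V=\sum f_iV_i+c\,\Theta$, where $f_i=i_V\alpha_i$ and $c\in K$. Then
\[
[\Theta,V]=\sum\Theta(f_i)V_i+\sum f_i[\Theta,V_i]+\Theta(c)\Theta .
\]
By Lemma \ref{velocity}(3) the fields $[\Theta,V]$ and $[\Theta,V_i]$ lie in $K\Theta$. Therefore $\Theta(f_i)=0$ for all $i$.

The kernel of $\Theta$ is a subfield of $K$ which depends only on the line $K\Theta$, so it is invariant under $G$. Its transcendence degree is less than $n$ because $\Theta\neq0$. Since $G$ is primitive, the kernel is $k$.
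\end{proof}

\begin{proposition}\label{prim}
If in addition $G$ is small, then $G^{(n)}=1$.
\end{proposition}

\begin{proof}
By Lemma \ref{velocity}(2) the group $G$ acts linearly on $E$. Let $\Lambda\subset\GL(E)$ be the Zariski closure of its image.

For a family $g$ in $G$ over $S$, the matrix of $g_s^*$ has the entries $\alpha_i(g_s^*V_j)$. As functions on $S\times X$ they are regular on an open set meeting every fibre. They are constant on each fibre, and hence are regular functions of $s$. So families containing the identity are mapped into the identity component of $\Lambda$, and $\Lambda$ is connected. By Theorem \ref{tits} it is triangular, and its derived length is at most $\dim E=n-1$. Thus the connected group $H=G^{(n-1)}$ acts trivially on $E$.

For families in $H$, Lemma \ref{velocity}(1) now says that the class in $E$ of a velocity field is additive under products and changes sign under inversion. Hence this class vanishes for every commutator family $(s,t)\mapsto g_s^{-1}h_t^{-1}g_sh_t$ of families $g,h$ in $H$.

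Let $\mathcal S$ consist of all finite products of such commutator families, where $g$ and $h$ contain the identity. All velocity fields of families in $\mathcal S$ lie in $K\Theta$, and the members of these families make up $H^{(1)}=G^{(n)}$. If $G^{(n)}\neq1$, then its field of invariants is $k$ by Lemma \ref{normal}. By Lemma \ref{orbit} the velocity fields of some family in $\mathcal S$ then span $\Der_k(K)$ over $K$. This is impossible for $n\geq2$.
\end{proof}

We have now all the parts of the proof of the alternative.

\begin{theorem}\label{main}
Let $X$ be a variety of dimension $n$. A connected subgroup $G\subset\Bir(X)$ either contains a nonabelian free group or is solvable of derived length at most $2n$.
\end{theorem}

\begin{proof}
Let $G\neq1$ be small and connected. We use induction on $n$.

For $n=1$, $G$ is a group of automorphisms of a smooth projective curve. In genus at least two it is finite, and in genus one it is metabelian. In genus zero it is a virtually solvable subgroup of $\operatorname{PGL}_2(k)$. It is then finite, or contained in a Borel subgroup or in the normalizer of a torus, and these two groups are metabelian. In all cases $G^{(2)}$ is finite, and so it is trivial by Lemma \ref{basic}.

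Let $n\geq2$. If $G$ is not primitive, Proposition \ref{imprim} applies. Otherwise $K^G=k$ by Lemma \ref{normal}, and by Lemma \ref{line} we may replace $X$ by a variety $\tilde X$ of the same dimension on which $G$ preserves a line field. If $G$ is not primitive on $\tilde X$, we apply Proposition \ref{imprim} there. If it is primitive, we apply Proposition \ref{prim}.
\end{proof}

\begin{corollary}\label{AZ}
Let $X$ be an affine variety and let $G\subset\Aut(X)$ be generated by connected algebraic subgroups $G_1,\ldots,G_r$. Then $G$ is a solvable algebraic group or contains a nonabelian free group. If all $G_i$ are unipotent, for instance flows of LNDs, then in the first case $G$ is unipotent.
\end{corollary}

\begin{proof}
The group $G$ is connected. If it is small, it is solvable by Theorem \ref{main}. By \cite{KZ}, a solvable subgroup of $\Aut(X)$ generated by finitely many connected algebraic subgroups is an affine algebraic group. The unipotent elements of a connected solvable affine algebraic group form a subgroup, which gives the last claim.
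\end{proof}

\begin{corollary}
Let $X$ be an affine variety. A closed subgroup of the ind-group $\Aut(X)$ contains a nonabelian free group, or else its identity component is solvable.
\end{corollary}

\begin{proof}
A connected ind-group is an increasing union of irreducible varieties \cite{FK}. Hence the identity component is connected in the sense of Definition \ref{deffam}.
\end{proof}

\section{Finitely Generated Groups and Laws}

A finitely generated group contains no nonconstant families with which to form velocity fields. We replace these fields by $p$-adic logarithms.

\subsection{Identities of Lie algebras of vector fields}
An \textit{identity} of a Lie algebra is a Lie polynomial with rational coefficients which vanishes on it. In characteristic zero every identity is equivalent to a system of multilinear ones. Identities therefore pass to extensions of scalars, to subalgebras, to quotients and to associated graded algebras. The filtration in the next proof is the standard one for transitive Lie algebras \cite{GS}.

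\begin{lemma}\label{sl2}
Let $L$ be a Lie algebra over a field $F$ of characteristic zero. Assume that $L$ has a proper subalgebra $L_0$ of finite codimension with $L^{(2)}+L_0=L$. Then every identity of $L$ holds in $\sltwo(\C)$.
\end{lemma}

\begin{proof}
We may assume that $F$ is algebraically closed, and it suffices to show that the identities hold in $\sltwo(F)$. Let $M$ be a maximal proper subalgebra containing $L_0$. If the image of $M$ in $\mathfrak{gl}(L/M)$ is not solvable, it contains a copy of $\sltwo(F)$ by Levi's theorem, and we are done.

Otherwise Lie's theorem gives $W\notin M$ with $[M,W]\subset M+FW$. Then $M+FW$ is a subalgebra, so it equals $L$. Put $M_j=L$ for $j<0$, $M_0=M$, and
\[
M_{j+1}=\{V\in M_j:[V,L]\subset M_j\}\qquad(j\geq0).
\]
Induction with the Jacobi identity gives $[M_i,M_j]\subset M_{i+j}$. Consider the associated graded algebra, with $\gr_j=M_j/M_{j+1}$, and let $f\in\gr_{-1}$ be the class of $W$. By the definition of $M_{j+1}$, the bracket with $f$ maps $\gr_j$ injectively into $\gr_{j-1}$ for $j\geq0$. Thus every $\gr_j$ has dimension at most one.

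If $\gr_1=0$, then $M_1$ is an ideal of codimension at most two. This gives $L^{(2)}\subset M_1\subset M$, against our assumption. So there is a nonzero $e\in\gr_1$. Then $h=[e,f]\neq0$ and $[h,f]=cf$ with $c\neq0$. From $[h,[e,f]]=0$ we get $[h,e]=-ce$. Hence $e,h,f$ span a copy of $\sltwo(F)$ in the associated graded algebra.
\end{proof}

Let $p$ be an odd prime. Let $A=\Z_p\langle z_1,\ldots,z_n\rangle$ be the ring of power series over $\Z_p$ whose coefficients tend to zero. An \textit{analytic vector field} is a derivation $\sum a_i\,\partial/\partial z_i$ with $a_i\in A\otimes\Q_p$.

\begin{corollary}\label{vf}
If a Lie algebra $L$ of analytic vector fields is not solvable, then every identity of $L$ holds in $\sltwo(\C)$.
\end{corollary}

\begin{proof}
The ranks of the derived algebras $L^{(j)}$ over the fraction field of $A$ are positive and do not increase with $j$. Choose $P=L^{(j)}$ such that $P$ and $P^{(2)}$ have the same rank $r$. A nonzero element of $A$ does not vanish identically on $\Z_p^n$, so there is a point $x\in\Z_p^n$ at which the values of $P^{(2)}$ span a space of dimension $r$. Apply Lemma \ref{sl2} to $P$ and the subalgebra of fields vanishing at $x$.
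\end{proof}

\subsection{The Lie algebra spanned by the logarithms}
Let $\E$ be the $p$-adically complete ring of $\Z_p$-linear endomorphisms of $A$, and let $\mathcal D$ be the group of algebra automorphisms of $A$ which lie in $1+p\E$. The following lemma is known, see \cite{BL} and \cite{CX}. We recall its proof for the reader's convenience.

\begin{lemma}\label{padic}
Let $X$ be a variety of dimension $n$ and $\Gamma\subset\Aut(X)$ a finitely generated subgroup. For some odd prime $p$, a subgroup $\Gamma_0$ of finite index in $\Gamma$ embeds in $\mathcal D$.
\end{lemma}

\begin{proof}
Replace $X$ by its smooth locus. There are a finitely generated subring $R\subset k$ and a smooth separated model $\mathcal X$ of $X$ over $R$, with a section, to which the action of $\Gamma$ extends. By Cassels' embedding theorem \cite{Cs}, $R$ embeds in $\Z_p$ for some odd $p$. We regard $\mathcal X$ as a scheme over $\Z_p$, and let $\Gamma_0$ be the kernel of the action on the finite set $\mathcal X(\Z/p^2)$.

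The completed local ring of $\mathcal X$ at the closed point of the section is $\Z_p[[y_1,\ldots,y_n]]$, where the section is $y=0$. The group $\Gamma_0$ acts on this ring, and the action is faithful since the generic fibre of $\mathcal X$ is irreducible. An element $\gamma\in\Gamma_0$ acts by a substitution $\gamma(y)=B_0+B_1y+\cdots$. As it fixes all points $y\in(p\Z/p^2)^n$, we have $B_0\equiv0 \bmod p^2$ and $B_1\equiv I\bmod p$. Hence $p^{-1}\gamma(pz)$ belongs to $A^n$ and is congruent to $z$ modulo $p$. These substitutions define the embedding.
\end{proof}

Since $p$ is odd, $\exp\colon p\E\to1+p\E$ and $\log$ are inverse bijections, and the Campbell--Hausdorff formula holds on $p\E$, see \cite[Ch.~II, \S8]{Bo}. For $\gamma\in\mathcal D$ put $V_\gamma=\log\gamma$. For $t\in\Z_p$ the operator $\gamma^t=\exp(tV_\gamma)$ is a limit of integer powers of $\gamma$, and so lies in $\mathcal D$. Differentiating at $t=0$ shows that $V_\gamma$ is an analytic vector field.

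A product of fixed elements of $\mathcal D$ and of factors $\gamma_i^{\pm t_j}$ is a power series in the $t_j$ whose coefficients lie in $\E$ and tend to zero. We will use the \textit{identity principle}: if such a product equals $1$ whenever all $t_j$ lie in $p^m\Z$, then it equals $1$ as a power series.

\begin{proposition}\label{nolaw}
A subgroup $\Gamma_0\subset\mathcal D$ which satisfies a law is solvable.
\end{proposition}

\begin{proof}
Let $L$ be the closure in $\E\otimes\Q_p$ of the set $\{cV_\gamma:c\in\Q_p,\ \gamma\in\Gamma_0\}$. It consists of analytic vector fields. For $\gamma,\eta\in\Gamma_0$ we have
\[
V_\gamma+V_\eta=\lim_{m\to\infty}p^{-m}V_{\gamma^{p^m}\eta^{p^m}},\qquad
[V_\gamma,V_\eta]=\lim_{m\to\infty}p^{-m}\bigl(V_{\gamma^{p^m}\eta\,\gamma^{-p^m}}-V_\eta\bigr).
\]
Since $V_{\gamma^c}=cV_\gamma$ for $c\in\Z$, and $\Z$ is dense in $\Z_p$, the first formula shows that $L$ is a vector space. The second shows that it is a Lie algebra.

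The free group of rank two contains free groups of all finite ranks, so $\Gamma_0$ satisfies a law $w$ in two letters. Write
\[
\log w(e^a,e^b)=\sum_{i,j} P_{ij}(a,b),
\]
where $P_{ij}$ is a Lie polynomial with rational coefficients, homogeneous of bidegree $(i,j)$. We have $w(\gamma^s,\eta^t)=1$ for all integers $s,t$. By the identity principle $P_{ij}(V_\gamma,V_\eta)=0$ for all $i,j$. By homogeneity and continuity every $P_{ij}$ is an identity of $L$.

Suppose $L$ is not solvable. By Corollary \ref{vf} all $P_{ij}$ vanish on $\sltwo(\C)$. Then $w=1$ near the unit of $\operatorname{SL}_2(\C)^2$, and hence everywhere. This is impossible, because $\operatorname{SL}_2(\C)$ contains a nonabelian free group. Thus $L$ is solvable.

Let $L_j$ be the closure of $L^{(j)}$, so that $[L_j,L_j]\subset L_{j+1}$. Put $N_j=\{\gamma\in\Gamma_0:V_\gamma\in L_j\}$. By the Campbell--Hausdorff formula $N_j$ is a subgroup, and $\gamma\mapsto V_\gamma$ induces a homomorphism from $N_j$ to the additive group $L_j/L_{j+1}$ with kernel $N_{j+1}$. Since $N_0=\Gamma_0$ and $N_j=1$ for large $j$, the group $\Gamma_0$ is solvable.
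\end{proof}

\begin{theorem}\label{laws}
Let $X$ be a variety and $\Gamma\subset\Aut(X)$ a finitely generated subgroup. Either $\Gamma$ is virtually solvable, or its profinite completion $\hat\Gamma$ contains a nonabelian free group. In the second case $\Gamma$ satisfies no law.
\end{theorem}

\begin{proof}
Take $\Gamma_0\subset\mathcal D$ as in Lemma \ref{padic} and assume that it is not solvable. The image of $\Gamma_0$ in $(1+p\E)/(1+p^m\E)$ is finitely generated, nilpotent and of finite exponent, so it is finite. The closure $\mathcal G$ of $\Gamma_0$ in $\mathcal D$ is therefore a profinite group. It is a quotient of the open subgroup $\hat\Gamma_0$ of $\hat\Gamma$.

For a nontrivial word $w$ in two letters let $Z_w\subset\mathcal G^2$ be the closed set on which $w=1$. Suppose that $Z_w$ has an interior point. Then it has an interior point $(a,b)\in\Gamma_0^2$. Let $\gamma,\eta\in\Gamma_0$ be arbitrary. For large $m$ and all $t\in p^m\Z$ we have
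\[
w\bigl(a(a^{-1}\gamma)^t,\;b(b^{-1}\eta)^t\bigr)=1.
\]
By the identity principle this also holds for $t=1$, that is, $w(\gamma,\eta)=1$. So $w$ is a law of $\Gamma_0$, contrary to Proposition \ref{nolaw}.

Hence all $Z_w$ are nowhere dense. By Baire's theorem some pair in $\mathcal G^2$ lies in none of them, and so freely generates a free group. Any lift of this pair to $\hat\Gamma_0$ does the same. Finally, a law of $\Gamma$ would hold in $\hat\Gamma$ by continuity, which is impossible.
\end{proof}

\end{document}
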